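\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{colorlinks, citecolor=black, linkcolor=black, urlcolor=black}

\theoremstyle{plain}
\newtheorem{outtheorem}{Theorem}
\renewcommand{\theouttheorem}{\Alph{outtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Id}{Id}

\title{Finite lifetime of closed universes with non-abelian symmetry}
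\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a globally hyperbolic spacetime with compact Cauchy hypersurfaces and a compact connected non-abelian group of isometries has finite lifetime and finite volume, provided it is vacuum or its matter satisfies the dominant energy and non-negative pressures conditions. This proves the weak form of the Closed-Universe Recollapse Conjecture for such spacetimes, in every dimension and every cohomogeneity. We also bound the lifetime and the volume explicitly by the initial data.
\end{abstract}

\maketitle

\section{Introduction}\label{section:1}

The Einstein equation for a spacetime $(M^{n+1},g)$, $n\geq 3$, reads
\[
\ric-\tfrac12 R\,g=T,
\]
where $\ric$ and $R$ are the Ricci and scalar curvatures of $g$, and $T$ is the stress-energy tensor. The spacetime is \textit{vacuum} if $T=0$. It satisfies the \textit{dominant energy condition} if $T(v,w)\geq0$ for all future-directed timelike $v,w$, and it has \textit{non-negative pressures} if $T(e,e)\geq0$ for all spacelike $e$.

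By a \textit{closed universe} we mean a globally hyperbolic spacetime with compact Cauchy hypersurfaces. Its \textit{lifetime} is the supremum of the lengths of its timelike curves.

Suppose that $\ric\geq0$ on timelike vectors. By Hawking's theorem (see \cite[Chapter 14]{on}), a closed universe which is everywhere expanding at one moment began a finite time ago. More generally, McCann and Ohanyan \cite{mo} have recently proved Bartnik's conjecture that a closed universe of this kind either splits or contains an incomplete timelike geodesic. Neither result prevents the universe from expanding forever, as the Kasner solutions on a torus do. On the other hand, the Friedmann dust solutions on $S^3$ stop expanding and collapse, however fast they expand at first.

The \textit{Closed-Universe Recollapse Conjecture}, which goes back to Marsden and Tipler \cite{mt} and to Barrow, Galloway and Tipler \cite{bgt}, asserts that this behavior is forced by the topology. It concerns closed universes with ordinary matter whose Cauchy hypersurfaces, like $S^3$ or $S^1\times S^2$, carry metrics of positive scalar curvature. Its \textit{weak form} states that their lifetime is finite, and its strong form asks in addition for a maximal hypersurface (see \cite{br}). We consider only the weak form.

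There are two classical positive results, both for $n=3$. Lin and Wald \cite{lw1,lw2} treated the Bianchi IX universes, where $SU(2)$ acts transitively on space, assuming the dominant energy condition and non-negative average pressure. Burnett \cite{bu91,bu95} treated spherical symmetry, assuming the dominant energy condition and non-negative radial pressure, and he bounded the lifetime by the initial data. In the first case the Einstein equation is an ordinary differential equation. In the second the orbit space is a surface, and the proof rests on the mass function of the round orbits. We know of no published result without a smallness or sign assumption on the data that allows orbit spaces of arbitrary dimension.

Both settings have a compact connected non-abelian group of symmetries. By a theorem of Lawson and Yau \cite{ly}, every closed manifold with an effective action of such a group admits a metric of positive scalar curvature. Our first main result is that this symmetry alone suffices.

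\begin{outtheorem}\label{thm:A}
Let $(M^{n+1},g)$, $n\geq3$, be a closed universe which is vacuum or, more generally, satisfies the dominant energy condition and has non-negative pressures. If a compact connected non-abelian Lie group acts effectively and isometrically on $M$, then $M$ has finite lifetime and finite volume. In particular, every timelike geodesic is incomplete both to the future and to the past.
\end{outtheorem}

Nothing is assumed about the codimension or the shape of the orbits, and singular orbits and fixed points are allowed. For example, Theorem \ref{thm:A} covers all $SU(2)$-invariant vacuum universes with slices $S^4$, $\mathbb{CP}^2$ or $S^1\times S^3$. It also covers all $SO(3)$-invariant ones with slices $S^n$ or $S^2\times Y$, where $Y$ is any closed manifold. Such a universe may begin by expanding in every direction. Indeed, any invariant metric of constant scalar curvature $-n(n-1)$, with the identity as shape operator, solves the vacuum constraints.

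The idea of the proof comes from Araujo's theorem that awesome homogeneous Ricci flows with non-contractible universal cover have finite extinction time \cite{ara}, which builds on work of B\"ohm \cite{boe} and Nikonorov \cite{n}. Those flows may also begin by expanding in every direction. Araujo diagonalizes the metric against the Killing form and derives scale-invariant curvature bounds in the longest directions. He uses them to limit the growth of the metric, and then feeds the growth bound back to obtain a definite rate of collapse. We apply this scheme to the orbits of a compact semisimple group $G$. The quantity we follow is the sum of the eigenvalues of the orbit metric,
\[
a^2\coloneqq\sum_i g(X_i,X_i),
\]
where the Killing fields $X_i$ come from a basis of the Lie algebra that is orthonormal for the negative of the Killing form.

The maximum principle used for the Ricci flow is not available here, because $a$ obeys a wave equation. Moreover, the rotation of the eigenspaces contributes a term of the wrong sign to that equation. Both difficulties disappear if we combine it with the Raychaudhuri equation and move along the geodesics of the conformal metric $a^2g$. The weighted area element $A$ of such a congruence, as a function of the spacetime volume $v$ that it has swept out, then satisfies
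\[
\frac{d^2A}{dv^2}\leq-\frac1{2A}.
\]

This leads to two quantitative results, which imply Theorem \ref{thm:A}. They require only the \textit{orbital convergence condition} of Definition \ref{def:occ}, which is weaker than the energy conditions above. Given a $G$-invariant spacelike Cauchy hypersurface $\Sigma$, with future unit normal $\nu$, mean curvature $H$ and Riemannian measure $d\sigma$, we set
\begin{equation}\label{eq:mu}
\mu\coloneqq 4a\exp\left((\nu a+aH)^2\right)
\end{equation}
on $\Sigma$, with $\mu\coloneqq0$ where $a=0$.

\begin{outtheorem}\label{thm:B}
Let $(M^{n+1},g)$ be a globally hyperbolic spacetime with a non-trivial isometric action of a compact connected semisimple Lie group $G$, satisfying the orbital convergence condition. Let $\Sigma$ be a $G$-invariant spacelike Cauchy hypersurface. Then the domain of dependence of every relatively compact open set $\Omega\subset\Sigma$ satisfies
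\[
\vol D(\Omega)\leq\int_\Omega\mu\,d\sigma .
\]
\end{outtheorem}

If $\Sigma$ is compact, let $S$ be the best constant in the Sobolev inequality
\begin{equation}\label{eq:sobolev}
\|\varphi\|_{L^{n/(n-1)}(\Sigma)}\leq S\,\|D\varphi\|_{L^1(\Sigma)}
\end{equation}
for Lipschitz functions $\varphi$ vanishing on a set of measure at least $\sigma(\Sigma)/2$.

\begin{outtheorem}\label{thm:C}
In the setting of Theorem \ref{thm:B}, suppose that $\Sigma$ is compact. Then the lifetime of $M$ is at most
\[
4K+(4n+2)\sqrt{2K\delta},\qquad\text{where}\quad K\coloneqq(n+1)\max_\Sigma\mu,\quad \delta\coloneqq S\,\sigma(\Sigma)^{1/n}.
\]
\end{outtheorem}

Like Burnett's bound, this one involves only the metric, the second fundamental form and the group action on one slice. For $n=3$ the finiteness of the lifetime in Theorem \ref{thm:A} amounts to the results of Lin--Wald and Burnett. Even in that dimension, however, Theorem \ref{thm:C} applies to further matter models. It allows electromagnetic and Yang--Mills fields, whose radial pressure can be negative.

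Several other ingredients have precedents. Conformal geodesics were used by Shen and Ye \cite{sy} to prove Riemannian diameter bounds. Giving area and volume different weights is an idea from the spectral Bishop--Gromov theorem of Antonelli and Xu \cite{ax}. Our passage from volume to lifetime combines a Lorentzian form of the linear volume growth argument of Calabi and Yau \cite{yau} with the level set method of De Giorgi and Stampacchia. Earlier estimates of spacetime volume by initial data, such as \cite{tg,gs,gh}, concern a bounded range of proper time or start from a contracting slice. See also \cite{min} for volume growth in future complete universes.

The paper is organized as follows. In Section \ref{section:2} we recall some causality theory, construct invariant Cauchy hypersurfaces and discuss the energy condition. Section \ref{section:3} contains the pointwise algebraic bounds. In Section \ref{section:4} we turn them into the differential inequality above and prove Theorem \ref{thm:B}. In Section \ref{section:5} we deduce Theorems \ref{thm:C} and \ref{thm:A}.

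\section{Spacetimes with non-abelian symmetry}\label{section:2}

A \textit{spacetime} is a smooth, connected, time-oriented Lorentzian manifold of signature $(-,+,\dots,+)$. Spacelike hypersurfaces are assumed smooth. We write $\Box=\Div\nabla$, and $I^\pm$ for chronological futures and pasts. The Lorentzian distance $d(q,p)$ is the supremum of the lengths of the future-directed causal curves from $q$ to $p$, and it is zero if there are none. If $\Omega$ is an open subset of a spacelike Cauchy hypersurface, then $D(\Omega)$ is the open set of points $z$ such that every inextendible causal curve through $z$ meets $\Omega$.

We will use the following facts about a globally hyperbolic spacetime $M$.
\begin{enumerate}[({F}1)]
\item There is a smooth function $\tau\colon M\to\mathbb R$ with past-directed timelike gradient which maps every inextendible timelike curve onto $\mathbb R$ \cite{bs}. All Cauchy hypersurfaces are connected and homeomorphic to each other \cite[Chapter 14]{on}.
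\item The function $d$ is finite and continuous, and if $d(q,p)>0$, then $q$ and $p$ are joined by a timelike geodesic of length $d(q,p)$ \cite[Chapter 14]{on}. Moreover, $d$ is locally Lipschitz on the set $\{d>0\}$ \cite[Theorem 3.6]{mc}.
\item If $\Sigma$ is a spacelike Cauchy hypersurface, then every $z\in M\setminus\Sigma$ lies on a geodesic normal to $\Sigma$ which has no focal point of $\Sigma$ strictly between $\Sigma$ and $z$ \cite[Theorem 14.44]{on}.
\end{enumerate}

From now on $(M,g)$ is globally hyperbolic, and $G$ is a compact connected semisimple Lie group acting isometrically and non-trivially on $M$.

\begin{lemma}\label{lemma:invariant slices}
The spacetime $M$ is foliated by $G$-invariant spacelike Cauchy hypersurfaces. In particular, all orbits are spacelike.
\end{lemma}

\begin{proof}
Take $\tau$ as in (F1) and let $\bar\tau(z)\coloneqq\int_G\tau(h\cdot z)\,dh$, where $dh$ is the Haar probability measure. Since $G$ is connected, it preserves the time orientation. Hence $\nabla\bar\tau$ is an average of past-directed timelike vectors, so it is itself past-directed timelike. Along an inextendible timelike curve each function $\tau\circ h$ increases from $-\infty$ to $+\infty$, and by monotone convergence so does $\bar\tau$. The level sets of $\bar\tau$ therefore have the required properties.
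\end{proof}

Let $B$ be the Killing form of the Lie algebra $\mathfrak g$ of $G$. Our background metric is the $\Ad(G)$-invariant inner product $Q\coloneqq-B$. Let $E_1,\dots,E_N$ be a $Q$-orthonormal basis of $\mathfrak g$ and let $X_1,\dots,X_N$ be the induced Killing fields on $M$. Then
\[
[X_i,X_j]=\sum_l c_{ijl}X_l,\qquad c_{ijl}=-Q([E_i,E_j],E_l).
\]
The constants $c_{ijl}$ are totally skew-symmetric. Since $\ad E_j$ is skew-symmetric, they satisfy
\begin{equation}\label{eq:casimir}
\sum_{i,l}c_{ijl}^2=-B(E_j,E_j)=1\qquad\text{for every }j.
\end{equation}

By Lemma \ref{lemma:invariant slices}, each $X_i$ is spacelike wherever it is non-zero. Hence $a^2=\sum_ig(X_i,X_i)$ is a smooth non-negative function. It does not depend on the basis, so it is $G$-invariant. Its zero set is the fixed point set of $G$. This set is nowhere dense, because a Killing field that vanishes on an open set vanishes identically.

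\begin{definition}[\textit{Orbital convergence condition}]\label{def:occ}
We say that the \textit{orbital convergence condition} holds if
\begin{enumerate}[(i)]
\item $\ric(\nu,\nu)\geq0$ for every timelike vector $\nu$, and
\item $\ric(\nu,\nu)\geq\ric(e,e)$ whenever $\nu$ is a unit timelike vector orthogonal to an orbit and $e$ is a unit vector tangent to that orbit at the same point.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemma:energy}
The dominant energy condition and non-negative pressures together imply the orbital convergence condition.
\end{lemma}

\begin{proof}
Let $\nu,e_1,\dots,e_n$ be any orthonormal basis with $\nu$ timelike. Put $\rho=T(\nu,\nu)$, $p_\alpha=T(e_\alpha,e_\alpha)$ and $P=\sum_\alpha p_\alpha$. From $\ric=T-\frac{P-\rho}{n-1}\,g$ we obtain
\begin{equation}\label{eq:matter}
\begin{split}
(n-1)\ric(\nu,\nu)&=(n-2)\rho+P,\\
(n-1)\big(\ric(\nu,\nu)-\ric(e_1,e_1)\big)&=(n-3)(\rho-p_1)+2(P-p_1).
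\end{split}
\end{equation}
The hypotheses give $0\leq p_\alpha\leq\rho$, so both right-hand sides are non-negative.
\end{proof}

\begin{remark}
The inequalities in Definition \ref{def:occ} are linear in $T$, so matter models that satisfy them can be combined freely. Lemma \ref{lemma:energy} covers collisionless matter and perfect fluids with $0\leq p\leq\rho$. A non-positive cosmological constant is allowed. So is a $G$-invariant massless scalar field $\phi$, which contributes $d\phi\otimes d\phi$ to $\ric$. Finally, let $n=3$ and let $T$ be trace-free and satisfy the dominant energy condition, as it does for electromagnetic and Yang--Mills fields. Then $P=\rho$, and the right-hand sides of \eqref{eq:matter} are $2\rho\geq0$ and $2(\rho-p_1)\geq0$.
\end{remark}

\section{Algebraic bounds for the Killing fields}\label{section:3}

We begin with a scale-invariant bound which holds for every orbit, whatever its shape. It takes the place of the bound for the Ricci curvature in the longest direction in \cite[Lemma 3.1]{ara} and \cite[Theorem 3.1]{boe}.

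\begin{lemma}\label{lemma:orbit}
Let $z\in M$ with $a(z)>0$, and let $e_1,\dots,e_k$ be an orthonormal basis of $T_z(G\cdot z)$. Then $k\geq2$ and
\begin{equation}\label{eq:orbit}
\sum_{i=1}^N\sum_{j,l=1}^k g(\nabla_{e_j}X_i,e_l)^2\geq\frac k4\geq\frac12 .
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side does not depend on the choice of either orthonormal basis. We choose the $E_i$ so that at $z$
\[
g(X_i,X_j)=x_i\delta_{ij},\qquad x_1,\dots,x_k>0,\quad x_{k+1}=\dots=x_N=0,
\]
and we take $e_j=X_j/\sqrt{x_j}$. Then $E_{k+1},\dots,E_N$ span the isotropy subalgebra. Hence $c_{ijl}=0$ if exactly two of the indices exceed $k$. Set
\[
C_1\coloneqq\sum_{i,j,l\leq k}c_{ijl}^2,\qquad C_2\coloneqq\sum_{i>k}\ \sum_{j,l\leq k}c_{ijl}^2 .
\]
Summing \eqref{eq:casimir} over $j\leq k$ gives the Casimir identity (cf.\ \cite[Lemma 1.5]{wz})
\begin{equation}\label{eq:wz}
C_1+2C_2=k.
\end{equation}
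If $k=1$, then $C_1=C_2=0$ by skew-symmetry, which contradicts \eqref{eq:wz}. Thus $k\geq2$.

The Koszul formula for Killing fields gives, at $z$,
\begin{align*}
2g(\nabla_{X_j}X_i,X_l)&=g([X_j,X_i],X_l)+g([X_j,X_l],X_i)+g(X_j,[X_i,X_l])\\
&=c_{ijl}\,(x_i-x_j-x_l).
\end{align*}
So the left-hand side of \eqref{eq:orbit} equals
\begin{equation}\label{eq:sum}
\frac14\sum_{i=1}^N\sum_{j,l\leq k}c_{ijl}^2\,\frac{(x_i-x_j-x_l)^2}{x_jx_l}.
\end{equation}
For $i>k$ the fraction is $(x_j+x_l)^2/(x_jx_l)\geq4$. For $i\leq k$ we may replace it by its average over the cyclic permutations of $(i,j,l)$. For positive numbers $\alpha,\beta,\gamma$ this average is
\[
\frac13\sum_{\mathrm{cyc}}\frac{(\alpha-\beta-\gamma)^2}{\beta\gamma}
=1+\frac1{3\alpha\beta\gamma}\sum_{\mathrm{cyc}}\alpha(\alpha-\beta)(\alpha-\gamma)\geq1,
\]
by Schur's inequality. Therefore \eqref{eq:sum} is at least $C_1/4+C_2$, which is at least $k/4$ by \eqref{eq:wz}.
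\end{proof}

To deal with fixed points, we fix $\epsilon>0$ and work with the smooth $G$-invariant functions
\[
b\coloneqq\sqrt{a^2+\epsilon^2},\qquad u\coloneqq\log b .
\]
We call a spacelike hypersurface, not necessarily closed, \textit{adapted} if all the $X_i$ are tangent to it. We denote its future unit normal by $\nu$, its shape operator by $LY=\nabla_Y\nu$, and its mean curvature by $H=\tr L$. Its gradient and its Levi-Civita connection are both denoted by $D$.

Since $\nabla X_i$ is skew-symmetric, every vector $Y$ tangent to an adapted hypersurface satisfies
\begin{equation}\label{eq:mixed}
g(\nabla_\nu X_i,Y)=-g(\nabla_YX_i,\nu)=g(LX_i,Y).
\end{equation}
In particular,
\begin{equation}\label{eq:nu b}
b\,\nu b=\tfrac12\,\nu(a^2)=\sum_ig(LX_i,X_i).
\end{equation}
It follows that $|\nu b|\leq|L|\,a$, and that $|\nu a|\leq|L|\,a$ where $a>0$. So the function $\mu$ in \eqref{eq:mu} is continuous.

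The next two lemmas control the space derivatives and the time derivatives of the Killing fields.

\begin{lemma}\label{lemma:space}
At every point of an adapted hypersurface where $a>0$,
\[
\sum_i|DX_i|^2-2|Db|^2\geq\frac12 .
\]
\end{lemma}

\begin{proof}
Let $V$ be the tangent space to the orbit, and let $\pi$ be the orthogonal projection onto $V$. By Lemma \ref{lemma:orbit}, the $V\times V$ blocks of the skew-symmetric maps $DX_i$ contribute at least $1/2$ to $\sum_i|DX_i|^2$. This settles the case $Db=0$.

Otherwise put $\xi=Db/|Db|$. This vector is orthogonal to $V$, since $b$ is $G$-invariant. Adding the $\xi\times V$ and $V\times\xi$ blocks, we get
\[
\sum_i|DX_i|^2\geq\frac12+2\sum_i|\pi D_\xi X_i|^2 .
\]
On the other hand $X_i\in V$, so the Cauchy--Schwarz inequality gives
\[
b\,|Db|=\sum_ig(\pi D_\xi X_i,X_i)\leq b\,\Big(\sum_i|\pi D_\xi X_i|^2\Big)^{1/2}.\qedhere
\]
\end{proof}

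\begin{lemma}\label{lemma:time}
At every point of an adapted hypersurface,
\[
b^2|L|^2-2\sum_i|LX_i|^2+(\nu b)^2\geq0 .
\]
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n$ be an orthonormal basis with $Le_\alpha=\lambda_\alpha e_\alpha$. Define
\[
w_\alpha\coloneqq b^{-2}\sum_ig(X_i,e_\alpha)^2,\qquad \eta\coloneqq\sum_\alpha\sqrt{w_\alpha}\,e_\alpha .
\]
Then $|\eta|^2=a^2/b^2\leq1$, so $\Pi\coloneqq\Id-g(\eta,\cdot)\,\eta$ is positive semidefinite. Using \eqref{eq:nu b}, we have
\[
\sum_i|LX_i|^2=b^2\sum_\alpha w_\alpha\lambda_\alpha^2=b^2|L\eta|^2,\qquad
\nu b=b\sum_\alpha w_\alpha\lambda_\alpha=b\,g(L\eta,\eta).
\]
Hence the expression in the statement is $b^2$ times
\[
|L|^2-2|L\eta|^2+g(L\eta,\eta)^2=\tr(\Pi L\Pi L)=\big|\Pi^{1/2}L\,\Pi^{1/2}\big|^2\geq0.\qedhere
\]
\end{proof}

\section{The volume of domains of dependence}\label{section:4}

We now convert the algebraic bounds into a dynamical one. The foliations in the next proposition are the $G$-invariant Gaussian foliations of the conformal metric $\hat g\coloneqq b^2g$.

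\begin{proposition}\label{prop:monotone}
Assume the orbital convergence condition. Let $s$ be a smooth function on an open set $U\subset M$, increasing to the future, such that $g(\nabla s,\nabla s)=-b^2$ and $X_is=0$ for all $i$. On the level sets of $s$ define $\Phi\coloneqq\nu b+bH$. Then
\[
b\,\nu\Phi\leq-\frac12\qquad\text{on }U.
\]
\end{proposition}

\begin{proof}
The level sets are adapted, and $\nu=-\nabla s/b$. For $Y\perp\nu$ we have
\[
g(\nabla_\nu\nu,Y)=b^{-2}\,\nabla^2s(\nabla s,Y)=\tfrac12b^{-2}\,Y(-b^2)=-Yu .
\]
Thus $\nabla_\nu\nu=-Du=-\nabla u-(\nu u)\,\nu$, and
\[
\Div(\nabla_\nu\nu)=-\Box u-\nu(\nu u)-H\,\nu u .
\]
The Raychaudhuri equation $\nu H=\Div(\nabla_\nu\nu)-|L|^2-\ric(\nu,\nu)$ therefore becomes
\[
\nu(H+\nu u)=-\Box u-H\,\nu u-|L|^2-\ric(\nu,\nu).
\]
Since $\Phi=b\,(H+\nu u)$, we obtain
\begin{equation}\label{eq:raychaudhuri}
-b\,\nu\Phi=b^2\,\Box u-(\nu b)^2+b^2|L|^2+b^2\ric(\nu,\nu).
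\end{equation}

Next we compute $\Box u$. By \eqref{eq:mixed}, the Lorentzian square norm of $\nabla X_i$ is $|DX_i|^2-2|LX_i|^2$. The Bochner formula for Killing fields then gives
\[
\tfrac12\Box b^2=\sum_i\left(|DX_i|^2-2|LX_i|^2-\ric(X_i,X_i)\right).
\]
As $b^2=e^{2u}$, we also have $\frac12\Box b^2=b^2\,\Box u+2|Db|^2-2(\nu b)^2$. Substituting into \eqref{eq:raychaudhuri} yields
\begin{align*}
-b\,\nu\Phi={}&\Big(\sum_i|DX_i|^2-2|Db|^2\Big)
+\Big(b^2|L|^2-2\sum_i|LX_i|^2+(\nu b)^2\Big)\\
&+\Big(\epsilon^2\ric(\nu,\nu)+\sum_i\big(|X_i|^2\ric(\nu,\nu)-\ric(X_i,X_i)\big)\Big).
\end{align*}
Where $a>0$, the first bracket is at least $1/2$ by Lemma \ref{lemma:space}. The second is non-negative by Lemma \ref{lemma:time}. The third is non-negative by Definition \ref{def:occ}, because $\nu$ is orthogonal to the orbits. The set $\{a>0\}$ is dense, so the inequality holds on all of $U$ by continuity.
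\end{proof}

As in \cite{ara}, we use our differential inequality twice. It first limits the growth, and then the growth bound makes the rate of collapse uniform.

\begin{lemma}\label{lemma:ode}
Let $I\subset\mathbb R$ be an open interval containing $0$, and let $A\colon I\to(0,\infty)$ be a smooth function with $A''\leq-1/(2A)$. Then $I$ has length at most $4A(0)\exp(A'(0)^2)$.
\end{lemma}

\begin{proof}
Put $A_*\coloneqq A(0)\exp(A'(0)^2)$. After reflecting $I$ we may assume that $A'(0)\geq0$. Since $A$ is concave, $A\leq A(0)$ to the left of $0$. To the right of $0$, and as long as $A'\geq0$, we have
\[
\left((A')^2+\log A\right)'=2A'\Big(A''+\frac1{2A}\Big)\leq0,
\]
so $A\leq A_*$ there. Once $A'$ is negative, it stays negative. Hence $A\leq A_*$ on all of $I$.

It follows that $A''\leq-1/(2A_*)$. If $[v-h,v+h]\subset I$, then
\[
-2A_*<A(v+h)+A(v-h)-2A(v)\leq-\frac{h^2}{2A_*},
\]
and therefore $2h<4A_*$.
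\end{proof}

We are ready to prove Theorem \ref{thm:B}. The set $\Omega$ need not be $G$-invariant, and this will matter in Section \ref{section:5}.

\begin{theorem}\label{theo:volume}
Assume the orbital convergence condition, and let $\Sigma$ be a $G$-invariant spacelike Cauchy hypersurface. Then $\vol D(\Omega)\leq\int_\Omega\mu\,d\sigma$ for every relatively compact open set $\Omega\subset\Sigma$.
\end{theorem}

\begin{proof}
The metric $\hat g=b^2g$ is smooth and $G$-invariant, and $\Sigma$ is a spacelike Cauchy hypersurface for it. For $x\in\Sigma$, let $s\mapsto F(s,x)$ be the future-directed unit speed $\hat g$-geodesic normal to $\Sigma$ with $F(0,x)=x$. Let $I_x$ be the largest open interval around $0$ on which this geodesic is defined and $dF_{(s,x)}$ is invertible. Then
\[
\mathcal O\coloneqq\{(s,x)\mid x\in\Sigma,\ s\in I_x\}
\]
is open in $\mathbb R\times\Sigma$, and $F$ is a local diffeomorphism on $\mathcal O$. By the Gauss lemma for $\hat g$,
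\[
F^*g=-b^{-2}ds^2+g_s\qquad\text{on }\mathcal O,
\]
where the $g_s$ are Riemannian metrics on open subsets of $\Sigma$. Moreover, $F(s,h\cdot x)=h\cdot F(s,x)$ for all $h\in G$. Hence $s$, viewed locally as a function on $M$, satisfies the hypotheses of Proposition \ref{prop:monotone}, and $\nu=b\,\partial_s$.

Write the measure of $g_s$ as $\omega(s,x)\,d\sigma$. Then $\omega(0,x)=1$ and $\nu\omega=H\omega$, and the volume measure of $F^*g$ is $b^{-1}\omega\,ds\,d\sigma$. Fix $x$ and define on $I_x$
\[
v(s)\coloneqq\int_0^s b^{-1}\omega\,ds',\qquad A\coloneqq b\,\omega .
\]
Taking $v$ as the parameter, we have $d/dv=\omega^{-1}\nu$. By Proposition \ref{prop:monotone},
\[
\frac{dA}{dv}=\nu b+bH=\Phi,\qquad
\frac{d^2A}{dv^2}=\frac{\nu\Phi}{\omega}\leq-\frac1{2b\,\omega}=-\frac1{2A}.
\]
Lemma \ref{lemma:ode}, applied to the interval $v(I_x)$, now gives
\begin{equation}\label{eq:ray volume}
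\int_{I_x}b^{-1}\omega\,ds\leq\mu_\epsilon(x),\qquad
\mu_\epsilon\coloneqq 4b\exp\left((\nu b+bH)^2\right)\big|_\Sigma .
\end{equation}

Let $z\in D(\Omega)$. By (F3) applied to $\hat g$, either $z=F(s,x)$ with $(s,x)\in\mathcal O$, or $z$ is a focal point, that is, a critical value of $F$. The critical values form a null set by Sard's theorem. In the first case $x\in\Omega$, because a timelike curve meets $\Sigma$ at most once. So the area formula and \eqref{eq:ray volume} give
\[
\vol D(\Omega)\leq\int_\Omega\int_{I_x}b^{-1}\omega\,ds\,d\sigma\leq\int_\Omega\mu_\epsilon\,d\sigma .
\]
By \eqref{eq:nu b}, the functions $\mu_\epsilon$ with $\epsilon\leq1$ are uniformly bounded on $\Omega$, and they converge pointwise to $\mu$ as $\epsilon\to0$. The claim follows by dominated convergence.
\end{proof}

\section{The Recollapse Conjecture for non-abelian symmetry}\label{section:5}

In general a spacetime of finite volume may contain timelike curves of infinite length. We now show that the local estimate of Theorem \ref{theo:volume} rules this out in our setting. In this section all geodesics and distances refer to $g$, and $\Sigma$ is a compact $G$-invariant spacelike Cauchy hypersurface.

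Fix $p\in I^+(\Sigma)$ and consider
\[
f\colon\Sigma\to[0,\infty),\quad f(x)\coloneqq d(x,p),\qquad\Omega_\lambda\coloneqq\{x\in\Sigma\mid f(x)>\lambda\}.
\]
By (F2), $f$ is continuous, and it is locally Lipschitz where it is positive. Hence $(f-\lambda)_+$ is Lipschitz on $\Sigma$ for every $\lambda>0$. The following lower bound does not use the symmetry.

\begin{proposition}\label{prop:cone}
Suppose that $\ric\geq0$ on timelike vectors. Then for every $\lambda>0$,
\[
\int_{\Omega_\lambda}(f-\lambda)\sqrt{1+|Df|^2}\,d\sigma\leq(n+1)\vol D(\Omega_\lambda).
\]
\end{proposition}

\begin{proof}
Let $\mathcal H\subset T_pM$ be the hyperboloid of past-directed unit timelike vectors, with its Riemannian measure $dw$, and let $\gamma_w(r)=\exp_p(rw)$. Each $\gamma_w$ meets $\Sigma$ exactly once, and transversally, say at $r=\ell(w)$. Thus $\ell$ is smooth, and so is the map
\[
\Psi\colon\mathcal H\to\Sigma,\qquad\Psi(w)\coloneqq\gamma_w(\ell(w)).
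\]
Let $\theta(r,w)\,dr\,dw$ be the pullback of the volume measure under $(r,w)\mapsto\gamma_w(r)$.

For an orthonormal basis $\xi_1,\dots,\xi_n$ of $T_w\mathcal H$, the vector $d\Psi(\xi_j)$ differs from $(d\exp_p)_{\ell w}(\ell\xi_j)$ by a multiple of $\gamma_w'$. Evaluating the volume density on $\gamma_w',d\Psi(\xi_1),\dots,d\Psi(\xi_n)$ therefore gives
\begin{equation}\label{eq:jacobian}
\theta(\ell(w),w)=|g(\gamma_w',\nu)|\,\Jac\Psi(w).
\end{equation}

Let $\Omega'\subset\Omega_\lambda$ be the set where $f$ is differentiable. It has full measure by Rademacher's theorem. Consider the Borel set
\[
W\coloneqq\{w\in\mathcal H\mid\Psi(w)\in\Omega',\ \ell(w)=f(\Psi(w))\}.
\]
For $w\in W$ the segment $\gamma_w|_{[0,\ell(w)]}$ is maximizing, and $\Psi(W)=\Omega'$ by (F2). We draw three consequences from maximality.

First, vary this segment through timelike curves joining $p$ to points of $\Sigma$ near $x=\Psi(w)$. Their lengths bound $f$ from below, with equality at $x$. By the first variation formula, $Df(x)$ is, up to sign, the component of $\gamma_w'$ tangent to $\Sigma$. Hence
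\begin{equation}\label{eq:boost}
|g(\gamma_w',\nu)|=\sqrt{1+|Df(x)|^2}.
\end{equation}

Second, there are no conjugate points to $p$ for $0<r<\ell=\ell(w)$. By the Raychaudhuri equation and the curvature assumption, $r\mapsto\theta(r,w)^{1/n}$ is concave on $[0,\ell]$. It vanishes at $0$, so $\theta(r,w)\geq(r/\ell)^n\,\theta(\ell,w)$. Consequently
\begin{equation}\label{eq:bishop}
\int_\lambda^\ell\theta(r,w)\,dr\geq\frac{\ell^{n+1}-\lambda^{n+1}}{(n+1)\,\ell^n}\,\theta(\ell,w)\geq\frac{\ell-\lambda}{n+1}\,\theta(\ell,w).
\end{equation}

Third, two distinct maximizing segments from $p$ cannot meet at an interior point. So $(r,w)\mapsto\gamma_w(r)$ is injective on $\{w\in W,\ \lambda<r<\ell(w)\}$. Every point $z$ of the image lies in $I^+(\Sigma)$ and has $d(z,p)>\lambda$. If a causal curve runs from $y\in\Sigma$ to $z$, then $f(y)\geq d(z,p)>\lambda$. The image is therefore contained in $D(\Omega_\lambda)$.

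Combining this with \eqref{eq:jacobian}, \eqref{eq:boost}, \eqref{eq:bishop} and the area formula, we conclude that
\begin{align*}
(n+1)\vol D(\Omega_\lambda)&\geq(n+1)\int_W\int_\lambda^{\ell(w)}\theta(r,w)\,dr\,dw\\
&\geq\int_W\Big((f-\lambda)\sqrt{1+|Df|^2}\Big)(\Psi(w))\,\Jac\Psi(w)\,dw\\
&\geq\int_{\Omega'}(f-\lambda)\sqrt{1+|Df|^2}\,d\sigma.\qedhere
\end{align*}
\end{proof}

Comparing the upper and the lower bound for $\vol D(\Omega_\lambda)$ at every level $\lambda$ proves Theorem \ref{thm:C}.

\begin{theorem}\label{theo:lifetime}
Assume the orbital convergence condition, and let $K=(n+1)\max_\Sigma\mu$ and $\delta=S\,\sigma(\Sigma)^{1/n}$. Then every timelike curve in $M$ has length at most $4K+(4n+2)\sqrt{2K\delta}$.
\end{theorem}

\begin{proof}
The constant $S$ is finite because $\Sigma$ is compact and connected. Also $K>0$, by Theorem \ref{theo:volume} with $\Omega=\Sigma$. For $p$ and $f$ as above, set
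\[
m(\lambda)\coloneqq\sigma(\Omega_\lambda),\qquad y(\lambda)\coloneqq\int_\Sigma(f-\lambda)_+\,d\sigma=\int_\lambda^\infty m(t)\,dt .
\]
Proposition \ref{prop:cone} and Theorem \ref{theo:volume} give
\begin{equation}\label{eq:levels}
\int_{\Omega_\lambda}(f-\lambda)\sqrt{1+|Df|^2}\,d\sigma\leq K\,m(\lambda)\qquad\text{for all }\lambda>0 .
\end{equation}
Dropping the gradient and letting $\lambda\to0$, we get $\int_\Sigma f\,d\sigma\leq K\sigma(\Sigma)$. Hence $m(2K)\leq\sigma(\Sigma)/2$.

Now let $\lambda\geq2K$. The Sobolev inequality \eqref{eq:sobolev} applies to $\varphi=(f-\lambda)_+^2$, and \eqref{eq:levels} shows that $\|D\varphi\|_{L^1}\leq2Km(\lambda)$. By H\"older's inequality,
\[
y^2\leq m\int_\Sigma\varphi\,d\sigma\leq m^{1+\frac1n}\,\|\varphi\|_{L^{n/(n-1)}}\leq2KS\,m^{2+\frac1n}.
\]
Put $c\coloneqq\sqrt{2KS}$ and $\zeta\coloneqq(y/c)^{1/(2n+1)}$. The last inequality says that $\zeta^{2n}\leq m$. The function $y$ is Lipschitz with $y'=-m$ almost everywhere, and it is positive for $\lambda<\max f$. Therefore
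\[
\zeta'=-\frac{m}{(2n+1)\,c\,\zeta^{2n}}\leq-\frac1{(2n+1)\,c}
\]
for almost every $\lambda$ with $2K<\lambda<\max f$. Since $\zeta(2K)\leq\sigma(\Sigma)^{1/(2n)}$ and $\zeta\geq0$, we obtain
\[
\max f\leq2K+(2n+1)\,c\,\sigma(\Sigma)^{1/(2n)}=2K+(2n+1)\sqrt{2K\delta}.
\]

As $p\in I^+(\Sigma)$ was arbitrary, this bounds the length of every future-directed timelike curve starting on $\Sigma$. Reversing the time orientation changes neither the hypotheses nor $\mu$, so the same bound holds to the past. Finally, every timelike curve extends to one that meets $\Sigma$, and so its length is at most twice this bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $G$ be the commutator subgroup of the given group. It is compact, connected and semisimple, and it acts non-trivially. By Lemma \ref{lemma:invariant slices} there is a $G$-invariant spacelike Cauchy hypersurface $\Sigma$, which is compact by (F1). The orbital convergence condition holds by Lemma \ref{lemma:energy}. Since $D(\Sigma)=M$, the volume is finite by Theorem \ref{theo:volume}. The lifetime is finite by Theorem \ref{theo:lifetime}.
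\end{proof}

\begin{remark}
Standard examples show the role of the hypotheses. The Kasner universes on a torus are vacuum and have infinite lifetime, so an abelian group does not suffice in Theorem \ref{thm:A}. Minkowski space shows that the Cauchy hypersurfaces must be compact. The static universe $\mathbb R\times S^n$ satisfies the dominant energy condition and part (i) of Definition \ref{def:occ}, so part (ii) cannot be omitted from Theorems \ref{thm:B} and \ref{thm:C}. Calogero and Heinzle \cite{ch} have found forever expanding Bianchi IX universes which satisfy these two conditions as well.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ax} G.~Antonelli and K.~Xu, \textit{New spectral Bishop--Gromov and Bonnet--Myers theorems and applications to isoperimetry}, arXiv:2405.08918.

\bibitem{ara} R.~Araujo, \textit{Long-time behavior of awesome homogeneous Ricci flows}, arXiv preprint, December 2023.

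\bibitem{bgt} J.~D. Barrow, G.~J. Galloway and F.~J. Tipler, \textit{The closed-universe recollapse conjecture}, Mon. Not. R. Astron. Soc. \textbf{223} (1986), 835--844.

\bibitem{bs} A.~N. Bernal and M.~S\'anchez, \textit{Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes}, Comm. Math. Phys. \textbf{257} (2005), 43--50.

\bibitem{boe} C.~B\"ohm, \textit{On the long time behavior of homogeneous Ricci flows}, Comment. Math. Helv. \textbf{90} (2015), 543--571.

\bibitem{bu91} G.~A. Burnett, \textit{Incompleteness theorems for the spherically symmetric spacetimes}, Phys. Rev. D \textbf{43} (1991), 1143--1149.

\bibitem{bu95} G.~A. Burnett, \textit{Lifetimes of spherically symmetric closed universes}, Phys. Rev. D \textbf{51} (1995), 1621--1631.

\bibitem{br} G.~A. Burnett and A.~D. Rendall, \textit{Existence of maximal hypersurfaces in some spherically symmetric spacetimes}, Class. Quantum Grav. \textbf{13} (1996), 111--123.

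\bibitem{ch} S.~Calogero and J.~M. Heinzle, \textit{On closed cosmological models that satisfy the strong energy condition but do not recollapse}, arXiv:1002.1913.

\bibitem{gh} L.~Garc\'ia-Heveling, \textit{Volume singularities in general relativity}, arXiv:2305.16995.

\bibitem{gs} M.~Graf and C.~Sormani, \textit{Lorentzian area and volume estimates for integral mean curvature bounds}, arXiv:2106.02319.

\bibitem{ly} H.~B. Lawson and S.-T. Yau, \textit{Scalar curvature, non-abelian group actions, and the degree of symmetry of exotic spheres}, Comment. Math. Helv. \textbf{49} (1974), 232--244.

\bibitem{lw1} X.-F. Lin and R.~M. Wald, \textit{Proof of the closed-universe-recollapse conjecture for diagonal Bianchi type-IX cosmologies}, Phys. Rev. D \textbf{40} (1989), 3280--3286.

\bibitem{lw2} X.-F. Lin and R.~M. Wald, \textit{Proof of the closed-universe recollapse conjecture for general Bianchi type-IX cosmologies}, Phys. Rev. D \textbf{41} (1990), 2444--2448.

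\bibitem{mt} J.~E. Marsden and F.~J. Tipler, \textit{Maximal hypersurfaces and foliations of constant mean curvature in general relativity}, Phys. Rep. \textbf{66} (1980), 109--139.

\bibitem{mc} R.~J. McCann, \textit{Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity}, Camb. J. Math. \textbf{8} (2020), 609--681.

\bibitem{mo} R.~J. McCann and A.~Ohanyan, \textit{Positive resolution of Bartnik's cosmological splitting conjecture}, arXiv:2606.03873.

\bibitem{min} E.~Minguzzi, \textit{Volume and area theorems for cosmological spacetimes via the Cauchy Busemann function}, arXiv:2611.38933.

\bibitem{n} Yu.~G. Nikonorov, \textit{On the Ricci curvature of homogeneous metrics on noncompact homogeneous spaces}, Siberian Math. J. \textbf{41} (2000), 349--356.

\bibitem{on} B.~O'Neill, \textit{Semi-Riemannian geometry with applications to relativity}, Academic Press, 1983.

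\bibitem{sy} Y.~Shen and R.~Ye, \textit{On stable minimal surfaces in manifolds of positive bi-Ricci curvatures}, Duke Math. J. \textbf{85} (1996), 109--116.

\bibitem{tg} J.-H. Treude and J.~D.~E. Grant, \textit{Volume comparison for hypersurfaces in Lorentzian manifolds and singularity theorems}, Ann. Global Anal. Geom. \textbf{43} (2013), 233--251.

\bibitem{wz} M.~Wang and W.~Ziller, \textit{Existence and non-existence of homogeneous Einstein metrics}, Invent. Math. \textbf{84} (1986), 177--194.

\bibitem{yau} S.-T. Yau, \textit{Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J. \textbf{25} (1976), 659--670.

\end{thebibliography}

\end{document}
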